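# Operator scaling with specified marginals: exact feasibility in randomized polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Franks characterized the completely positive maps that can be approximately scaled to prescribed marginals, and gave a scaling algorithm polynomial in $1/\varepsilon$. For marginals written in binary, this algorithm and its successors give only exponential bounds for deciding scalability. We decide scalability exactly in randomized polynomial time, and return a violated inequality when the answer is no. The same method decides membership in Brascamp–Lieb polytopes and semistability of quiver representations with binary weights. All of these problems are polynomial-time equivalent to polynomial identity testing. We also show that the scaling matrices themselves can require $\varepsilon^{-\Omega(1)}$ bits, even for nearly uniform marginals.

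## 1. Introduction

Let $\mathbf A=(A_1,\dots,A_r)$ be complex $m\times n$ matrices, the Kraus operators of a completely positive map. A *target* is a pair of nonincreasing nonnegative vectors $p\in\mathbb R^n$, $q\in\mathbb R^m$ with the same positive sum. An *$\varepsilon$-scaling* is a pair of invertible matrices $(g,h)$ such that $B_k=g^\dagger A_kh$ satisfy

$$
\Big\|\sum_k B_k^\dagger B_k-\operatorname{diag}p\Big\|\le\varepsilon,\qquad
\Big\|\sum_k B_kB_k^\dagger-\operatorname{diag}q\Big\|\le\varepsilon
$$

in Frobenius norm. We call $\mathbf A$ *scalable* to $(p,q)$ if $\varepsilon$-scalings exist for all $\varepsilon>0$. It is *triangularly scalable* if $g,h$ can be taken upper triangular.

In computational statements the matrices have entries in $\mathbb Q(\sqrt{-1})$, the target is rational, and $b$ is the total binary input length.

### Previous results

Franks [F] characterized both kinds of scalability. For targets of sum one, he gave a randomized algorithm that finds $\varepsilon$-scalings in time $\operatorname{poly}(b,1/\varepsilon,1/p_n,1/q_m)$. Deciding scalability this way requires exponentially small $\varepsilon$. He left two questions open: whether the decision problem can be solved in polynomial time, and whether $1/\varepsilon$ can be replaced by $\log(1/\varepsilon)$.

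To my knowledge, the best results on these questions are the following.

* **Arbitrary marginals.** Bürgisser, Franks, Garg, Oliveira, Walter and Wigderson [B1, B2] achieve time $\operatorname{poly}(b,1/\varepsilon)$, also for tensors. This solves a promise version of the decision problem. The recent method of Doğan, Sakabe and Walter [DSW] for optimizing symmetric convex functions over moment polytopes is also polynomial in $1/\varepsilon$.
* **Uniform marginals.** Decision is in P [GGOW1, IQS], and scaling takes time $\operatorname{poly}(b,\log(1/\varepsilon))$ [AGLOW].
* **Weights in unary.** There are pseudopolynomial algorithms for Brascamp–Lieb polytopes [GGOW2] and for King semistability [IOS].
* **Weights in binary.** Polynomial algorithms are known in special cases. These include rank-one representations [IOS], rank-two Brascamp–Lieb data [FSG], and moment cones of entire spaces of quiver representations [CCK, VW]. In August 2026 Hirai [H] gave new approximate algorithms for Brascamp–Lieb membership. He recorded that it was unknown whether the exact problem is NP-hard or polynomial-time solvable.
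* **Lower bounds.** Franks and Reichenbach [FR] proved exponential diameter lower bounds for scaling tensors with three marginals.

### New results

Let PIT be the problem of deciding whether an arithmetic circuit over $\mathbb Z$, with no degree bound, computes the zero polynomial. It lies in coRP.

**Theorem 1.**

(a) *There is a randomized $\operatorname{poly}(b)$-time algorithm, with error probability at most $2^{-b}$, that decides whether $\mathbf A$ is scalable to $(p,q)$. If it is not, the algorithm returns an inequality*
$$\sum_{j\in J}p_j\le\sum_{i\in I}q_i$$
*that fails for the given target and holds for every target to which $\mathbf A$ is scalable. Linear functions can be optimized exactly over the polytope of such targets of sum one in randomized polynomial time. The same statements hold for triangular scalability.*

(b) *With all numbers in binary, each of the following problems is equivalent to PIT under deterministic polynomial-time Turing reductions. In particular, each lies in BPP.*

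1. *Scalability.*
2. *Triangular scalability, which is Franks's $(P,Q)$-rank-nondecreasingness.*
3. *King semistability of a quiver representation.*
4. *Membership in a Brascamp–Lieb polytope.*

So the randomness can be removed if and only if PIT is in P. That would imply circuit lower bounds [KI].

Theorem 1 rests on a deterministic algebraic algorithm whose operation count does not depend on the weights.

**Theorem 2.** *Let $M$ be a representation of any quiver over an infinite field $\mathbb F$, with total dimension $N$ and $r$ arrows. Let $\theta_v$ be arbitrary real vertex weights. The least subrepresentation $W$ maximizing $\sum_v\theta_v\dim W_v$ can be computed deterministically using*

* *$\operatorname{poly}(N,r)$ field operations and zero tests, and*
* *$\operatorname{poly}(N)$ additions, subtractions and comparisons of weights.*

*The answer remains correct over every extension field of $\mathbb F$.*

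Franks's second question has a negative answer.

**Theorem 3.** *There is an infinite family of scalable instances and accuracies $\varepsilon\to0$ with the following properties.*

* *The matrices are $n\times n$ with entries in $\{0,\frac12,1\}$.*
* *The target has $q_i=\frac1n$ and $\frac1{2n}\le p_j\le\frac3{2n}$ for all $i,j$.*
* *The input length is polylogarithmic in $1/\varepsilon$.*
* *Every $\varepsilon$-scaling $(g,h)$ has an entry of modulus at least $2^{\varepsilon^{-1/5}}$.*

Hence no algorithm that writes $g,h$ as rational matrices in binary runs in time $\operatorname{poly}(b,1/p_n,1/q_m)\,\varepsilon^{-o(1)}$. The theorem does not rule out compressed output formats.

### Method

To prove Theorem 2, we round the weights to polynomial size and solve the rounded problem by a noncommutative rank computation. Either the instance shrinks, or the rank certificate yields a new linear operator that preserves the unknown optimum. We add this operator to the algebra generated by the arrows. That algebra can grow at most $N^2$ times.

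The plan of rounding and then fixing a constraint comes from Tardos [T]. Adding operators is analogous to adding precedence arcs in submodular minimization [IFF]. The reduction for small weights (Lemma 5) is known; see [IOS] and its references. The main new step is Lemma 8.

## 2. Results used

Regard the $A_k$ as maps $V\to U$. A pair of subspaces $(R,S)$ is *closed* if $A_kR\subseteq S$ for all $k$. Fix complete flags

$$0=F_0\subset\dots\subset F_n=V,\qquad U=G_0\supset\dots\supset G_m=0 .$$

In the *standard* flags, $F_j$ is spanned by the first $j$ basis vectors and $G_i$ is the kernel of the first $i$ coordinates. Put

$$J(R)=\{j:R\cap F_j\ne R\cap F_{j-1}\},\qquad I(S)=\{i:S\cap G_i\ne S\cap G_{i-1}\}.$$

Let $\Delta p_j=p_j-p_{j+1}$ with $p_{n+1}=0$, and similarly for $q$. Define

$$
\begin{aligned}
\Theta(R,S)&=\sum_{j\in J(R)}p_j-\sum_{i\in I(S)}q_i\\
&=\sum_j\Delta p_j\dim(R\cap F_j)-\sum_i\Delta q_i\dim\frac{S}{S\cap G_i}.
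\end{aligned}\tag{1}
$$

Call $(F,G)$ *good* if $\Theta\le0$ on all closed pairs.

**Franks's criterion** (the two main theorems of [F]). *The tuple $\mathbf A$ is triangularly scalable if and only if the standard flags are good. The following are equivalent: $\mathbf A$ is scalable; some pair of flags is good; every pair of flags in some nonempty Zariski-open set is good.*

In Franks's notation, $(S^\perp,R)$ is an independent pair. The standard flags for $g^\dagger\mathbf Ah$ correspond to their images under $h$ and $(g^\dagger)^{-1}$ for $\mathbf A$.

**Constructive noncommutative rank** (main theorem of [IQS]). *Let $\mathcal B$ be a linear space of matrices over an infinite field, given by a basis, and let $\mu=\max_S(\dim S-\dim\mathcal BS)$. With polynomially many field operations, one can deterministically find a maximizing subspace $S$, a polynomially bounded integer $d\ge1$, and an element of $\mathcal B\otimes\operatorname{Mat}_d$ whose kernel has dimension $d\mu$.*

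This is stated in [IQS] for square matrices. Padding with zeros gives the rectangular case.

**Wedderburn's theorem** [W]. *A finite-dimensional associative algebra spanned by nilpotent elements is nilpotent.*

**Identity testing** [ABKM]. *PIT is polynomial-time equivalent to deciding whether a circuit with gates $+,\times$, constants $0,\pm1$ and no variables evaluates to zero.*

The remaining two problems of Theorem 1 are defined as follows. A quiver representation $M$ is *King semistable* [K] if $\theta(M)=0$ and $\theta(W)\le0$ for all subrepresentations $W$, where $\theta(W)=\sum_v\theta_v\dim W_v$.

For surjections $B_j:\mathbb R^n\to\mathbb R^{n_j}$, the *Brascamp–Lieb polytope* consists of the vectors $c\ge0$ with

$$n=\sum_jc_jn_j,\qquad \dim Y\le\sum_jc_j\dim B_jY\quad\text{for all subspaces }Y.\tag{2}$$

These are exactly the exponents for which the Brascamp–Lieb constant is finite [BCCT].

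## 3. Proof of Theorem 2

An *instance* consists of:

* a vector space $M$ of dimension $N$;
* an algebra $\mathcal A\subseteq\operatorname{End}M$, given by a basis;
* nonzero idempotents $e_v\in\mathcal A$ with $\sum_v e_v=1$ and $e_ue_v=0$ for $u\ne v$;
* real weights $\theta_v$.

A *submodule* is an $\mathcal A$-invariant subspace $W$. Its weight is $\theta(W)=\sum_v\theta_v\dim e_vW$.

For a quiver representation, let $\mathcal A$ be generated by the vertex projections and the arrow maps. Submodules are then exactly subrepresentations. A basis of $\mathcal A$ is found by multiplying by generators until the span stabilizes.

Weights satisfy $\theta(X)+\theta(Y)=\theta(X\cap Y)+\theta(X+Y)$. So maximizers are closed under intersection, and there is a least maximizer $W(\theta)$.

**Lemma 4.** *If $\sigma_v\le\theta_v$ for all $v$, then $W(\sigma)\subseteq W(\theta)$.*

*Proof.* Put $X=W(\sigma)$ and $Y=W(\theta)$. Then
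$$\sigma(X)-\sigma(X\cap Y)\le\theta(X)-\theta(X\cap Y)=\theta(X+Y)-\theta(Y)\le0 .$$
So $X\cap Y$ maximizes $\sigma$, and therefore equals $X$. ∎

### 3.1 Small weights

Given integer weights $\sigma$, an integer $d\ge1$ and a submodule $W$, put

$$W^+=\bigoplus_{\sigma_v>0}e_vW\otimes\mathbb F^{d\sigma_v},\qquad W^-=\bigoplus_{\sigma_v<0}e_vW\otimes\mathbb F^{d|\sigma_v|}.$$

Then $\dim W^+-\dim W^-=d\,\sigma(W)$.

**Lemma 5.** *If $\sigma$ is integral and $|\sigma_v|\le K$ for all $v$, then $W(\sigma)$ can be computed in $\operatorname{poly}(N,K)$ operations. If $W(\sigma)=0$, one can also compute $d\le\operatorname{poly}(N,K)$ and an injective linear map $f:M^+\to M^-$ such that $f(W^+)\subseteq W^-$ for every submodule $W$.*

*Proof.* First take $d=1$. Let $\mathcal B\subseteq\operatorname{Hom}(M^+,M^-)$ consist of all block matrices in which each block from a copy of $e_uM$ to a copy of $e_vM$ lies in $e_v\mathcal Ae_u$. For every submodule $W$ we have $\mathcal BW^+\subseteq W^-$.

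Conversely, given a subspace $S\subseteq M^+$, let $W$ be the submodule generated by all components of all vectors of $S$. Then $S\subseteq W^+$. Also $\mathcal BS=W^-$, because the blocks can be chosen independently. Hence
$$\max_S(\dim S-\dim\mathcal BS)=\max_W\sigma(W),$$
and a maximizing $S$ yields a maximizing $W$.

Now apply [IQS]. If the maximum is zero, the element of $\mathcal B\otimes\operatorname{Mat}_d$ it returns is the required $f$. To find the least maximizer, apply the same procedure to the weights $(N+1)\sigma_v-1$, whose only maximizer is $W(\sigma)$. ∎

### 3.2 Removing cancellation between weights

Call an instance *reduced* if, for every composition factor $\Sigma$ of $M$, there is only one $v$ with $e_v\Sigma\ne0$.

**Lemma 6.** *In $\operatorname{poly}(N)$ operations one can either certify that the instance is reduced, or construct an instance of smaller dimension. In the second case there is an efficiently computable bijection between the submodules of the two instances that preserves inclusion and weight.*

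*Proof.* For each $u\ne v$, test whether $a'a$ is nilpotent, where $a$ ranges over a basis of $e_v\mathcal Ae_u$ and $a'$ over a basis of $e_u\mathcal Ae_v$.

Suppose all these products are nilpotent. They span the algebra $\mathcal J_{uv}=e_u\mathcal Ae_v\mathcal Ae_u$, which is nilpotent by Wedderburn's theorem. If a simple module $\Sigma$ had $e_u\Sigma\ne0$ and $e_v\Sigma\ne0$, then $\mathcal Ae_u\Sigma=\mathcal Ae_v\Sigma=\Sigma$. This would give $\mathcal J_{uv}e_u\Sigma=e_u\Sigma$, contradicting nilpotence. So the instance is reduced.

Suppose instead that some $x=a'a$ is not nilpotent. Let $e\ne0$ be the projection onto $\operatorname{im}x^N$ along $\ker x^N$. It has the form $e=xy$, where $y$ is a polynomial in $x$ that can be found by linear algebra. In particular $e\in e_u\mathcal Ae_u$. Put
$$\alpha=ae,\qquad\beta=eya',\qquad e'=\alpha\beta .$$
Then $\beta\alpha=e$, and $e'$ is a nonzero idempotent in $e_v\mathcal Ae_v$. For each submodule $W$, the maps $\alpha$ and $\beta$ are inverse bijections between $eW$ and $e'W$.

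Let $c=1-e'$. The new instance is the algebra $c\mathcal Ac$ acting on $cM$. Replace $e_u,e_v$ by the three idempotents
$$e,\qquad e_u-e,\qquad e_v-e',$$
with weights $\theta_u+\theta_v$, $\theta_u$ and $\theta_v$ respectively. Discard any that are zero.

The maps $W\mapsto cW$ and $W'\mapsto\mathcal AW'$ are mutually inverse. Indeed, $c\mathcal AW'=c\mathcal AcW'=W'$. Also $\mathcal AcW$ contains both $cW$ and $e'W=\alpha eW$, so it equals $W$. Weights are preserved because $\dim eW=\dim e'W$. ∎

### 3.3 Finding a new operator

The next lemma handles all low-rank elements of a matrix space at once, without finding them. It is in the spirit of Amitsur's lemma on locally linearly dependent operators.

**Lemma 7.** *Let $\varphi\mapsto\Gamma_\varphi$ be a linear map from a space $\Phi$ of dimension at most $s$ to $\operatorname{Mat}_L(\mathbb F)$, and let $\rho\ge1$ be an integer. In $\operatorname{poly}(s,L,\rho)$ operations one can compute a subspace $H\subseteq\mathbb F^L$ with $\dim H\le s^2\rho$ that contains the image of every $\Gamma_\varphi$ of rank at most $\rho$.*

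*Proof.* Start with $H_0=0$. Given $H_i$, each standard basis vector $x$ defines a subspace $\{\varphi:\Gamma_\varphi x\in H_i\}$ of $\Phi$. Greedily choose at most $s$ basis vectors whose subspaces have the same intersection as all $L$ of them. Put
$$H_{i+1}=H_i+\operatorname{span}\{\Gamma_\varphi x:\varphi\in\Phi,\ x\text{ chosen}\}.$$
The dimension grows by at most $s^2$.

If $\operatorname{im}\Gamma_\varphi\not\subseteq H_i$, then some chosen $x$ has $\Gamma_\varphi x\in H_{i+1}\setminus H_i$. Thus $\dim(H_i\cap\operatorname{im}\Gamma_\varphi)$ increases at every step until it reaches $\operatorname{rank}\Gamma_\varphi$. Take $H=H_\rho$. ∎

For $\theta\ne0$, define

$$K=3N^7,\qquad\sigma_v=\big\lfloor K\theta_v/\|\theta\|_\infty\big\rfloor .\tag{3}$$

Each $\sigma_v$ can be found with $O(K)$ additions, subtractions and comparisons, and $\max_v|\sigma_v|=K$. By Lemma 4,

$$W(\sigma)\subseteq W(\theta)\subseteq W(\sigma+\mathbf 1).\tag{4}$$

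**Lemma 8.** *Suppose the instance is reduced, $W(\sigma)=0$ and $W(\sigma+\mathbf 1)=M$. Then in $\operatorname{poly}(N)$ operations one can find an operator $z\in\operatorname{End}M\setminus\mathcal A$ that preserves $W^*=W(\theta)$.*

*Proof.*

**Step 1: three inequalities.** Every submodule has $\sigma(W)\le0$. Since $(\sigma+\mathbf 1)(M)\ge0$ and $\theta(W^*)\ge0$, we have
$$\sigma(M)\ge-N,\qquad\sigma(W^*)\ge-N.\tag{5}$$

Choose $v$ with $|\sigma_v|=K$, and a composition factor $Z_1/Z_0$ of $M$ on which $e_v$ is nonzero. The instance is reduced, so $|\sigma(Z_1)-\sigma(Z_0)|\ge K$. Both values are nonpositive. Hence some submodule $Z$ satisfies
$$\sigma(Z)\le-K.\tag{6}$$
The algorithm does not need to find $Z$.

**Step 2: a left inverse measures weight.** Take $d$ and $f$ from Lemma 5, and compute any left inverse $f':M^-\to M^+$ of $f$. By (5),
$$\dim\ker f'=-d\,\sigma(M)\le dN .$$

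Put $L=dK$, and view $M^+$ and $M^-$ as subspaces of $M\otimes\mathbb F^L$. Let $\Gamma\in\operatorname{End}(M\otimes\mathbb F^L)$ be the coordinate projection onto $M^-$ followed by $f'$. For a submodule $W$, let $\delta(W)$ be the rank of the map
$$W\otimes\mathbb F^L\longrightarrow(M/W)\otimes\mathbb F^L\tag{7}$$
induced by $\Gamma$.

We have $\Gamma(W\otimes\mathbb F^L)=f'(W^-)\subseteq M^+$. This space contains $f'f(W^+)=W^+$, and $M^+\cap(W\otimes\mathbb F^L)=W^+$. Therefore
$$\delta(W)=\dim f'(W^-)-\dim W^+=-d\,\sigma(W)-\dim(W^-\cap\ker f').$$
With (5) and (6), this gives
$$\delta(W^*)\le dN,\qquad\delta(Z)\ge d(K-N).\tag{8}$$

**Step 3: slices.** Let $\Phi$ be the space of linear functionals on $\operatorname{End}M$ that vanish on $\mathcal A$. Regard $\Gamma$ as an element of $\operatorname{End}M\otimes\operatorname{Mat}_L$, and put
$$\Gamma_\varphi=(\varphi\otimes\mathrm{id})(\Gamma)\in\operatorname{Mat}_L\qquad(\varphi\in\Phi).$$

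For a submodule $W$, choose a basis $(w_j)$ of $W$ and a basis $(\ell_i)$ of the functionals on $M$ that vanish on $W$. Define $\varphi^W_{ij}(x)=\ell_i(xw_j)$. An operator $x$ preserves $W$ if and only if every $\varphi^W_{ij}$ vanishes on $x$. In particular $\varphi_{ij}^W\in\Phi$.

In these bases, the map (7) is the block matrix with blocks $\Gamma_{\varphi^W_{ij}}$. There are at most $N^2$ blocks. So (8) implies:

* every block for $W^*$ has rank at most $dN$;
* some block for $Z$ has rank at least $d(K-N)/N^2>dN^5$.

**Step 4: separation.** Apply Lemma 7 with $s=N^2$ and $\rho=dN$. It gives $H$ with $\dim H\le dN^5$. Compute the subspace
$$\Phi'=\{\varphi\in\Phi:\operatorname{im}\Gamma_\varphi\subseteq H\}.$$
It contains every $\varphi^{W^*}_{ij}$ and omits some $\varphi^Z_{ij}$. Since $\Phi'\subsetneq\Phi$, the annihilator of $\Phi'$ in $\operatorname{End}M$ strictly contains $\mathcal A$. Choose $z$ in this annihilator but outside $\mathcal A$. Every $\varphi^{W^*}_{ij}$ vanishes on $z$, so $zW^*\subseteq W^*$. ∎

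### 3.4 The algorithm

Repeatedly perform the first step that applies, with $N$ denoting the current dimension.

1. If $M=0$ or $\theta=0$, the least maximizer is $0$. Pull it back through the earlier reductions and stop.
2. If Lemma 6 gives a smaller instance, pass to it.
3. Compute $\sigma$ by (3). If $W(\sigma)\ne0$ or $W(\sigma+\mathbf 1)\ne M$, pass to the module $W(\sigma+\mathbf 1)/W(\sigma)$. Use the induced algebra and discard idempotents that become zero.
4. Otherwise, replace $\mathcal A$ by the algebra generated by $\mathcal A$ and the operator $z$ of Lemma 8.

**Correctness.** Step 2 is correct by Lemma 6. In step 3, (4) shows that the new least maximizer is $W(\theta)/W(\sigma)$. Step 4 shrinks the set of submodules but keeps $W(\theta)$, which therefore remains the least maximizer.

**Cost.** Steps 2 and 3 reduce $\dim M$, and step 4 increases $\dim\mathcal A\le N^2$. So there are $O(N^3)$ rounds, each of polynomial cost. New weights arise only in step 2, by one addition each time. Hence rational weights keep polynomial bit length.

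**Extension fields.** An element of $\mathcal B\otimes\operatorname{Mat}_d$ with kernel dimension $d\mu$ shows that $\dim S-\dim\mathcal BS\le\mu$ for subspaces $S$ over any extension of $\mathbb F$. So the outputs of [IQS] remain valid there. All other steps are linear algebra. A run over $\mathbb F$ is thus also a valid run over every extension.

This proves Theorem 2. ∎

## 4. The algorithms of Theorem 1

**Bit complexity.** The field elements in the algorithm may become very large, so we store them as circuits. Let $\mathbb F=\mathbb Q(\sqrt{-1})(x_1,\dots,x_t)$. Represent each element as $(u+u'\sqrt{-1})/u''$, where $u,u',u''\in\mathbb Z[x_1,\dots,x_t]$ are computed by gates of one growing circuit and $u''\neq0$.

A field operation adds $O(1)$ gates, and a zero test is two PIT queries. So Theorem 2 over $\mathbb F$, or over $\mathbb Q$, runs in deterministic polynomial time with a PIT oracle. Answering the queries by the amplified randomized test gives total error at most $2^{-b}$.

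**Semistability and Brascamp–Lieb polytopes.** For semistability, check that $\theta(M)=0$ and that the maximum weight is $0$. Condition (2) is semistability for the star with central space $\mathbb R^n$ of weight $1$, arrows $B_j$, and leaves of weights $-c_j$.

**Triangular scalability.** Use the representation

$$\mathbb F^1\hookrightarrow\mathbb F^2\hookrightarrow\dots\hookrightarrow\mathbb F^n\xrightarrow{A_1,\dots,A_r}\mathbb F^m\twoheadrightarrow\dots\twoheadrightarrow\mathbb F^2\twoheadrightarrow\mathbb F^1 ,$$

where the outer maps include, or project onto, the initial coordinates. Give $\mathbb F^j$ on the left the weight $\Delta p_j$, and $\mathbb F^i$ on the right the weight $-\Delta q_i$.

The two middle components of a subrepresentation form a closed pair $(R,S)$. Given this pair, it is optimal to take $R\cap F_j$ on the left and the projections of $S$ on the right. By (1), the resulting weight is $\Theta(R,S)$.

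So Theorem 2 decides whether the standard flags are good over $\mathbb C$. If they are not, it returns a closed pair with $\Theta(R,S)>0$. Rank computations then give $J=J(R)$ and $I=I(S)$. By Franks's criterion, the corresponding inequality holds for every target to which $\mathbf A$ is triangularly scalable.

**General scalability.** Run the same procedure on $(XA_kY)_k$, where $X$ and $Y$ are square matrices of indeterminates. Every complex point $(X,Y)$ with algebraically independent entries defines an embedding $\mathbb F\to\mathbb C$. By the last sentence of Theorem 2, the answer and the sets $I,J$ are valid at every such point. These points are dense, so they meet every nonempty Zariski-open set.

If the maximum weight is $0$, then some pair of flags is good, and $\mathbf A$ is scalable.

Otherwise $\sum_Jp_j>\sum_Iq_i$. Let $(p',q')$ be any target to which $\mathbf A$ is scalable. By Franks's criterion, some algebraically independent point gives good flags for $(p',q')$. Hence $\sum_Jp'_j\le\sum_Iq'_i$. So the returned inequality is valid, and $\mathbf A$ is not scalable to $(p,q)$.

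**Optimization.** In both cases, the feasible targets of sum one are cut out by the ordering and normalization constraints together with inequalities whose coefficients are $0,\pm1$. We have a strong separation oracle for this polytope. The equivalence of separation and optimization [GLS, Theorem 6.4.9] gives exact linear optimization.

This proves Theorem 1(a), and the reductions to PIT in Theorem 1(b).

## 5. Reductions from identity testing

### 5.1 Circuits as linear maps

Consider a circuit without variables, with gates in topological order and output gate $o$ last. A gate $a$ has inputs $a_1,\dots,a_f$, where $f=f_a$. It is a complex constant ($f=0$), a sum ($f=2$), or a product ($f\ge1$, repeated inputs allowed).

Put $X_a=\mathbb C^{f+1}$, with coordinates $x_0,\dots,x_f$, and $U_a=\mathbb C^2$. Define $f$ *read maps* $X_a\to U_{a_j}$ and one *write map* $X_a\to U_a$ as follows.

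| Gate | $j$-th read map | Write map |
|---|---|---|
| constant $\kappa$ | none | $(x_0,\kappa x_0)$ |
| sum | $(x_0,x_j)$ | $(x_0,x_1+x_2)$ |
| product | $(x_{j-1},x_j)$ | $(x_0,x_f)$ |

This is a variant of Valiant's encoding of formulas by determinants [V]. Binary weights will take the place of copying subformulas.

Let $Y_a\subset U_a$ be the line spanned by $(1,\operatorname{val}a)$. Requiring the $j$-th read map to land in $Y_{a_j}$ determines $x_j$ from the earlier coordinates. These $f$ independent equations cut out a line $X_a^\circ\subseteq X_a$. The write map sends $X_a^\circ$ bijectively onto $Y_a$.

For each of the four problems we construct, in polynomial time, an instance whose answer is yes exactly when $\operatorname{val}o\ne0$. By [ABKM], this completes the proof of Theorem 1.

### 5.2 Problems 2–4

**Semistability.** Let $w_a$ be the number of directed paths from $a$ to $o$. It has polynomial bit length and satisfies
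$$w_{a'}=[a'=o]+\sum_{(a,j):\,a_j=a'}w_a.\tag{9}$$

Take the read and write maps as arrows. Give $X_a$ weight $w_a$ and $U_a$ weight $-w_a$. Add a vertex $X_*=\mathbb C$ of weight $w_*=1$, with the arrow $1\mapsto(1,0)\in U_o$. Summing (9) over $a'$ gives
$$\theta(M)=1+\sum_aw_a(f_a-1)=0 .$$

If $\operatorname{val}o=0$, the lines $X_a^\circ$, $Y_a$ and $X_*$ form a subrepresentation of weight $1$.

Suppose $\operatorname{val}o\ne0$. Take any subrepresentation, with components $R_a\subseteq X_a$, $S_a\subseteq U_a$ and $R_*\subseteq X_*$. Put $y_a=\dim\big((S_a+Y_a)/Y_a\big)$.

The read maps embed $R_a/(R_a\cap X_a^\circ)$ in $\bigoplus_j(S_{a_j}+Y_{a_j})/Y_{a_j}$. The write map embeds $R_a\cap X_a^\circ$ in $S_a\cap Y_a$. Hence
$$\dim R_a-\dim S_a\le\sum_jy_{a_j}-y_a .$$
Multiply by $w_a$ and sum over $a$. By (9), the right side sums to $-y_o$. Since $(1,0)\notin Y_o$, we also have $\dim R_*\le y_o$. So the subrepresentation has weight at most $0$.

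**Triangular scalability.** Put $V=X_*\oplus\bigoplus_aX_a$ and $U=\bigoplus_aU_a$, and extend each arrow by zero to a map $A_k:V\to U$. Order the summands by decreasing absolute weight. Let $p_j$ and $q_i$ be the absolute weights of the summands containing the respective coordinates.

Call a subspace *graded* if it is a direct sum of subspaces of the summands. Graded closed pairs are exactly subrepresentations, and on them $\Theta=\theta$ for the standard flags.

Given any closed pair $(R,S)$, let $R'\supseteq R$ be the sum of the projections of $R$ to the summands. Then $S'=\sum_kA_kR'=\sum_kA_kR$ is graded and contained in $S$. By (1), $\Theta(R',S')\ge\Theta(R,S)$. So the standard flags are good exactly when the representation is semistable.

**Brascamp–Lieb polytopes.** For real constants, the semistability argument also works over $\mathbb R$. Insert unary product gates so that the inputs of each gate are distinct. For $a$ a gate or $*$, the sum of the arrows leaving $X_a$ is then an injection $X_a\to U$. Call its image $H_a$.

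Put $C=\sum_aw_a\dim X_a$, including $a=*$. Form a list of subspaces $E_j\subseteq U$ with coefficients $c_j\ge0$: each $H_a$ with coefficient $w_a/C$, and each $U_a$ with coefficient $1-w_a/C$. For $S\subseteq U$,

$$
\begin{aligned}
C\Big(\sum_jc_j\dim(S\cap E_j)-\dim S\Big)
={}&\sum_aw_a\dim(S\cap H_a)-\sum_aw_a\dim(S\cap U_a)\\
&-C\Big(\dim S-\sum_a\dim(S\cap U_a)\Big).
\end{aligned}
$$

If $S$ is not graded, this is at most $C-C=0$. If $S$ is graded, it is the largest weight of a subrepresentation whose part in $U$ is $S$. For $S=U$ it is $0$.

Let $B_j$ be the transpose of a basis matrix of $E_j$. Then $\dim B_j(S^\perp)=\dim E_j-\dim(S\cap E_j)$. So (2) holds exactly when the representation is semistable.

### 5.3 General scalability

General scalings can mix the summands, so another construction is needed. We add padding that forces generic flags to carry out the computation one step at a time.

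**Lemma 9.** *Let $\mathbf B=(B_1,\dots,B_c)$ be maps $V\to U$ with $\operatorname{rank}B_1=1$. Let $\bar{\mathbf B}$ be the induced maps $V\to U/\operatorname{im}B_1$. Let $\mathbb C^{c-1}$ have basis $z_2,\dots,z_c$, and define $\hat{\mathbf B}:V\oplus\mathbb C\to U\oplus\mathbb C^{c-1}$ by*
$$\hat B_1(x,t)=(B_1x,0),\qquad\hat B_k(x,t)=(B_kx,tz_k)\quad(k\ge2).$$
*Let $(p,q)$ be a target for $\bar{\mathbf B}$. Suppose $\lambda>0$ is such that*
$$\hat p=(c\lambda,p),\qquad\hat q=(\underbrace{\lambda,\dots,\lambda}_{c},q)$$
*are nonincreasing. Then $\hat{\mathbf B}$ is scalable to $(\hat p,\hat q)$ if and only if $\bar{\mathbf B}$ is scalable to $(p,q)$.*

*Proof.* Let $v=(x,t)$ with $t\ne0$ and $B_1x\ne0$. The vectors $\hat B_kv$ are linearly independent. Let $S_0$ be their span.

The natural map $V\to(V\oplus\mathbb C)/\mathbb Cv$ is bijective. The natural map $U\to(U\oplus\mathbb C^{c-1})/S_0$ is surjective with kernel $\operatorname{im}B_1$. These maps identify the quotient of $\hat{\mathbf B}$ by the closed pair $(\mathbb Cv,S_0)$ with $\bar{\mathbf B}$. So in suitable bases
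$$\hat B_k=\begin{pmatrix}\sqrt\lambda\,u_k&*\\0&\bar B_k\end{pmatrix},$$
where $u_1,\dots,u_c$ are the standard basis columns of $\mathbb C^c$.

Suppose $\bar{\mathbf B}$ is scalable. The upper left blocks have marginals $c\lambda$ and $\lambda I_c$. Scale the lower right blocks to the desired accuracy. Then multiply the second block column by $\tau$ and the second block row by $\tau^{-1}$. As $\tau\to0$, the blocks $*$ tend to zero and the others are unchanged. So $\hat{\mathbf B}$ is scalable.

Suppose $\hat{\mathbf B}$ is scalable. Consider the conditions that $F_1=\mathbb Cv$ with $v$ as above, and that $G_c\cap S_0=0$. They define a nonempty Zariski-open set of pairs of flags, so some good pair satisfies them.

The subspaces $F_{j+1}/F_1$ and $(G_{c+i}+S_0)/S_0$ form complete flags for $\bar{\mathbf B}$. The preimage $(R,S)$ of a closed pair $(\bar R,\bar S)$ is closed, and
$$J(R)=\{1\}\cup(1+J(\bar R)),\qquad I(S)=\{1,\dots,c\}\cup(c+I(\bar S)).$$
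Therefore $0\ge\Theta(R,S)=c\lambda-c\lambda+\Theta(\bar R,\bar S)$. The induced flags are good, so $\bar{\mathbf B}$ is scalable. ∎

Transposing all matrices gives a dual lemma. In it, $\bar{\mathbf B}$ is the restriction of $\mathbf B$ to $\ker B_1$, the padding is transposed, and $p$ and $q$ exchange roles.

**The computation.** Let the circuit have $s$ gates, and put $X=\bigoplus_aX_a$ and $U=\bigoplus_aU_a$. List the read and write maps, extended by zero, as $A_1,\dots,A_{r-1}:X\to U$. Go gate by gate, placing each gate's reads before its write.

Let $A_r$ be block diagonal. On $X_a$ it is $x\mapsto(0,x_0)\in U_a$ for $a\ne o$, and on $X_o$ it is $x\mapsto(x_0,0)\in U_o$.

Set $X^0=X$ and $Y^0=0$. For $1\le i<r$ define

$$
(X^i,Y^i)=\begin{cases}
(X^{i-1}\cap A_i^{-1}Y^{i-1},\ Y^{i-1})&\text{if $A_i$ is a read},\\
(X^{i-1},\ Y^{i-1}+A_iX^{i-1})&\text{if $A_i$ is a write}.
\end{cases}
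$$

Let $\mathbf N^i$ be the tuple of induced maps $X^i\to U/Y^i$. By §5.1, the reads of gate $a$ cut $X_a$ down to $X_a^\circ$, one dimension at a time. Its write then adds the line $Y_a$. This gives two facts.

* In $\mathbf N^{i-1}$, the maps $A_1,\dots,A_{i-1}$ vanish and $A_i$ has rank one. We obtain $\mathbf N^i$ by restricting to its kernel (for a read) or dividing by its image (for a write).
* In $\mathbf N^{r-1}$, only $A_r:\bigoplus X_a^\circ\to\bigoplus U_a/Y_a$ remains. It is a diagonal $s\times s$ matrix, and it is invertible exactly when $\operatorname{val}o\ne0$.

**The padding.** If $A_i$ is a write, let $\mathbf Z^i$ be the tuple of maps $\mathbb C\to\langle z_{i+1},\dots,z_r\rangle$ whose $k$-th member sends $1$ to $z_k$ for $k>i$ and is zero for $k\le i$. If $A_i$ is a read, let $\mathbf Z^i$ be the transpose of this tuple. Put
$$\mathbf T^i=\mathbf N^i\oplus\mathbf Z^{i+1}\oplus\dots\oplus\mathbf Z^{r-1}.$$

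**The targets.** Put $c_i=r-i+1$ and $\lambda_{r-1}=1$. For $i<r-1$, let $\lambda_i=\lambda_{i+1}$ if $A_i$ and $A_{i+1}$ have the same type (read or write), and $\lambda_i=r\lambda_{i+1}$ otherwise.

Start from $p^{r-1}=q^{r-1}=(1,\dots,1)\in\mathbb R^s$. If $A_i$ is a write, put
$$p^{i-1}=(c_i\lambda_i,\,p^i),\qquad q^{i-1}=(\underbrace{\lambda_i,\dots,\lambda_i}_{c_i},\,q^i).$$
If $A_i$ is a read, exchange the two prefixes. These vectors are nonincreasing because $r\ge c_i>c_{i+1}$.

**Proposition 10.** *The tuple $\mathbf T^0$ is scalable to $(p^0,q^0)$ if and only if $\operatorname{val}o\ne0$. Its matrices have at most $r^2$ rows and columns. The target is integral, does not depend on the constants of the circuit, and has sum between $\lambda_1$ and $r^2\lambda_1$.*

*Proof.* Apply Lemma 9, or its dual, to the maps numbered $i,\dots,r$ of
$$\mathbf N^{i-1}\oplus\mathbf Z^{i+1}\oplus\dots\oplus\mathbf Z^{r-1}.$$
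The earlier maps vanish, and the $i$-th has rank one. Up to zero maps, $\hat{\mathbf B}=\mathbf T^{i-1}$ and $\bar{\mathbf B}=\mathbf T^i$. So $\mathbf T^{i-1}$ is scalable to $(p^{i-1},q^{i-1})$ exactly when $\mathbf T^i$ is scalable to $(p^i,q^i)$.

Finally, $\mathbf T^{r-1}$ consists of one square matrix and zero maps. It is scalable to the all-ones target exactly when that matrix is invertible.

The size bounds follow from $s\le r-1$, $c_i\le r$ and $\lambda_i\le\lambda_1$. ∎

The instance $(\mathbf T^0,p^0,q^0)$ is built without evaluating the circuit, and $\lambda_1\le r^r$. So the reduction takes polynomial time. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 3

We first make the marginals nearly uniform.

**Lemma 11.** *Let $\mathbf A:V\to U$ have a target $(p,q)$ of sum $D$, and let $C\ge2D$. Let $\tilde{\mathbf A}$ consist of the identity of $V\oplus U$ and the maps $(x,y)\mapsto(0,A_kx)$. Put*
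$$\tilde p=(C+p_1,\dots,C+p_n,\ C-q_m,\dots,C-q_1),\qquad\tilde q=(C,\dots,C).$$
*Then $\tilde{\mathbf A}$ is scalable to $(\tilde p,\tilde q)$ if and only if $\mathbf A$ is scalable to $(p,q)$.*

*Proof.* Since $\tilde q$ is constant, only the flag $\tilde F$ on the domain matters. For a generic flag, $\tilde F_n$ is the graph of a linear map $V\to U$. Every shear $(x,y)\mapsto(x,y+Bx)$ commutes with $\tilde{\mathbf A}$. So $\tilde{\mathbf A}$ is scalable exactly when it has a good flag with $\tilde F_n=V$.

Such flags correspond bijectively to pairs of flags $(F,G)$, through $\tilde F_j=F_j$ for $j\le n$ and $\tilde F_{n+m-i}=V\oplus G_i$.

Let $(\tilde R,\tilde S)$ be closed for $\tilde{\mathbf A}$, so that $\tilde R\subseteq\tilde S$. Put $R=\tilde R\cap V$, and let $S$ be the projection of $\tilde R$ to $U$. Then $\dim(\tilde R\cap(V\oplus G_i))=\dim R+\dim(S\cap G_i)$. Hence
$$\tilde\Theta(\tilde R,\tilde S)=\Theta(R,S)-C(\dim\tilde S-\dim\tilde R).$$
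Since $\Theta\le D$, this is negative unless $\tilde R=\tilde S$. In that case $(R,S)$ is closed. Conversely, every closed pair $(R,S)$ arises from $\tilde R=\tilde S=R\oplus S$. So $\tilde F$ is good exactly when $(F,G)$ is good. ∎

**The instances.** Fix a large integer $t$ and put $\eta=2^{-t^t}$. Take the circuit that starts with the constants $\kappa$ and $\frac12$, raises $\frac12$ to the $t$-th power $t$ times in succession, and adds $\kappa$. Each power is one product gate with $t$ inputs.

The value of this circuit is $\eta+\kappa$. It has $r=t^2+t+6$, and the type changes $2t+2$ times along the list of maps. So $\lambda_1=r^{2t+2}$, and the target of Proposition 10 has sum $D=t^{4t+O(1)}$.

Apply Proposition 10, then Lemma 11 with $C=2D$. We obtain $n\times n$ matrices with $n\le2r^2$, and an integral target of sum $D'=Cn$. Divide the target by $D'$ and call the result $(p,q)$.

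Let $\mathbf A$ be the tuple for $\kappa=0$ and $\mathbf A'$ the tuple for $\kappa=-\eta$. Then $\mathbf A$ is scalable to $(p,q)$ and $\mathbf A'$ is not. The two tuples differ by $\eta$ in a single entry. Set
$$\varepsilon=\frac1{4nD'}=t^{-4t+O(1)}.$$
The instance $(\mathbf A,p,q)$ has length $\operatorname{poly}(t)$, and its entries and target satisfy the bounds of Theorem 3.

**The lower bound.** Let $(g,h)$ be an $\varepsilon$-scaling of $\mathbf A$. Put $B_k=g^\dagger A_kh$ and $B'_k=g^\dagger A'_kh$. Since $\mathbf B'$ is not scalable, it has a closed pair $(R,S)$ with $\Theta(R,S)>0$ for the standard flags. By integrality, $\Theta(R,S)\ge1/D'$.

Write $\pi_E$ for the orthogonal projection onto $E$. We have
$$\operatorname{diag}p=\sum_j\Delta p_j\,\pi_{F_j},\qquad\operatorname{diag}q=\sum_i\Delta q_i\,\pi_{G_i^\perp}.$$
Also $\operatorname{Tr}(\pi_{F_j}\pi_R)\ge\dim(R\cap F_j)$ and $\operatorname{Tr}(\pi_{G_i^\perp}\pi_S)\le\dim\big(S/(S\cap G_i)\big)$. Hence
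$$\operatorname{Tr}(\pi_R\operatorname{diag}p)-\operatorname{Tr}(\pi_S\operatorname{diag}q)\ge\Theta(R,S)\ge1/D' .$$

Replacing the target by the marginals of $\mathbf B$ changes the left side by at most $2\sqrt n\,\varepsilon\le1/(2D')$. Using $(1-\pi_S)B'_k\pi_R=0$, we get

$$
\begin{aligned}
\frac1{2D'}&\le\sum_k\big(\|B_k\pi_R\|^2-\|\pi_SB_k\|^2\big)
\le\sum_k\|(1-\pi_S)B_k\pi_R\|^2\\
&\le\sum_k\|B_k-B'_k\|^2\le\eta^2\|g\|^2\|h\|^2 .
\end{aligned}
$$

So $\|g\|\,\|h\|\ge2^{t^t}/\sqrt{2D'}$. Some entry of $g$ or $h$ therefore has modulus at least $2^{t^t/2-O(t\log t)}$. Since $\varepsilon^{-1/5}=t^{4t/5+O(1)}$, this exceeds $2^{\varepsilon^{-1/5}}$ for large $t$. ∎
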